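\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\title{On the Smoluchowski equation with kernel $xy^\lambda+x^\lambda y$\\ at the gel point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the onset of gelation in Smoluchowski's coagulation equation for the non-solvable
kernels~$xy^\lambda+x^\lambda y$, $0<\lambda<1$, whose homogeneity~$\gamma=1+\lambda$ covers the whole
interval~$(1,2)$. We prove the scaling hypothesis for every such~$\lambda$. Up to scaling, there is
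exactly one self-similar profile with finite moments of orders~$\gamma$ and~$3$. It attracts every
solution with finite mass and finite third moment, at an explicit rate in a distance based on the
Laplace transform. Moreover, the exponent~$\tau$ of the size distribution at the gel point
satisfies~$2<\tau\leqslant2+\frac{\lambda}{3-\lambda}$, so that it is always strictly smaller than the
classical prediction~$\frac{\gamma+3}2$.
\end{abstract}

\section{Introduction}

\subsection{The coagulation model}

Smoluchowski's equation is the mean-field model for clusters which merge in pairs.
If~$f(t,\cdot)$ is the distribution of the cluster sizes~$x>0$ at time~$t$, it reads
\begin{equation}\label{model}
  \partial_tf(t,x)=\frac12\int_0^xK(y,x-y)f(t,y)f(t,x-y)\,\d y-f(t,x)\int_0^\infty K(x,y)f(t,y)\,\d y.
\end{equation}
Throughout the paper, the coagulation kernel is
\begin{equation}\label{kernel}
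  K(x,y)=xy^\lambda+x^\lambda y,\qquad0<\lambda<1.
\end{equation}
It has homogeneity~$\gamma=1+\lambda$, and it interpolates between the solvable kernels~$x+y$
and~$2xy$. Since~$\gamma>1$, the second moment of~$f$ blows up at a finite time~$T$, which we call
the gel point. The scaling hypothesis asserts that, as~$t\to T$,
\begin{equation}\label{ansatz}
  f(t,x)\approx s(t)^{-\tau}\,\Phi\big(x/s(t)\big),\qquad s(t)\approx(T-t)^{-\frac1{\gamma+1-\tau}},
\end{equation}
with an exponent~$\tau$ and a profile~$\Phi$ which do not depend on the initial datum, up to
scaling. The scaling region carries a vanishing fraction of the mass, so conservation of mass does
not determine~$\tau$. This exponent is an unknown of the problem.

\bigskip

The ansatz~\eqref{ansatz} comes from the physics literature~\cite{HEZ,vDE}, where the
value~$\tau=\frac{\gamma+3}2$, which corresponds to a constant flux of mass, was proposed. The numerical
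computations of Lee~\cite{Lee} later indicated that the true exponents differ from this prediction;
see the review~\cite{Ley}.

On the mathematical side, gelation is known to occur for large classes of kernels~\cite{EMP}, but
much less is known about the way in which it occurs. For~$K=xy$, the Laplace transform solves the
equation, and Menon and Pego~\cite{MP} determined all the profiles and their domains of attraction.
Breschi and Fontelos~\cite{BF} studied profiles for~$(xy)^{1-\epsilon}$ by perturbation of this case.
Bonacini, Niethammer and Vel\'azquez~\cite{BNV} constructed gelling self-similar solutions for the
diagonal kernel, where only clusters of equal size merge. In the non-gelling range~$\gamma<1$,
profiles exist for many kernels~\cite{EMR,FL05}. They are known to be unique for perturbations of the
constant kernel~\cite{NTV} and for inverse power laws~\cite{Lau}, and convergence was proved for bounded
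perturbations of the constant kernel in~\cite{CT}. We are not aware of a published convergence theorem
at the gel point for a non-solvable homogeneous kernel.

\bigskip

In this work we prove~\eqref{ansatz} for all the kernels~\eqref{kernel}, with no smallness assumption
on~$\lambda$, on~$1-\lambda$ or on the distance to the profile. Our scheme is taken from the work of
Frouvelle and Taing~\cite{FT} on the Fisher infinitesimal model without variability, where the moment
equations are not closed and the relevant scale is not known in advance. They rescale the solution by
its own moments, and they control ratios of moments by differential inequalities. They then compare the
rescaled solution with the profile in a distance between Fourier transforms, whose homogeneous weight
turns the rescaling into exponential decay. Such distances go back to~\cite{GTW}, and Laplace versions
were used for the solvable coagulation kernels in~\cite{CLT}.

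We keep these three steps. However, the unclosed terms vanish in the limit in~\cite{FT}, whereas here
they remain of order one. The new ingredient is a comparison principle which gives them a sign. After
a Lagrangian change of the Laplace variable, the solution issued from clusters of a single size turns
out to be extremal among all solutions. The idea of comparing with a steepest solution through a
single-crossing property is that of Kolmogorov, Petrovskii and Piskunov~\cite{KPP} for
reaction--diffusion fronts.

\bigskip

Section~\ref{sec-general} contains the Laplace formulation and the equations for the moments.
Section~\ref{sec-comparison} proves the comparison principle and constructs the profile.
Convergence and uniqueness are proved in Section~\ref{sec-convergence}. The exponent~$\tau$ is studied
in Section~\ref{sec-exponent}.

\subsection{Assumptions and main results}

For a nonnegative measure~$\nu$ on~$(0,\infty)$ we write~$M_p(\nu)=\int x^p\nu(\d x)$. We denote by~$\M$
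the set of nonzero such measures with~$M_{1+\lambda}+M_3<\infty$. The mass~$M_1$ may be infinite, as it
is for the profile. For~$\nu\in\M$ and~$q\geqslant0$, we set
\begin{gather*}
  \psi(q)=\int(e^{-qx}-1+qx)\,\nu(\d x),\qquad G(q)=\psi'(q)=\int x(1-e^{-qx})\,\nu(\d x),\\
  L(q)=\int x^\lambda(1-e^{-qx})\,\nu(\d x),
\end{gather*}
and we add the index~$\nu$ when needed. For~$\phi(x)=e^{-qx}-1+qx$ we have
\[\phi(x+y)-\phi(x)-\phi(y)=(1-e^{-qx})(1-e^{-qy}),\]
so testing~\eqref{model} against~$\phi$ leads to the following definition. Narrow convergence means
convergence against bounded continuous functions on~$(0,\infty)$.

\begin{definition}\label{def-solution}
A solution of~\eqref{model} is a family~$(f_t)_{0\leqslant t<T}$ in~$\M$ such that~$x^{1+\lambda}f_t$ is
narrowly continuous in~$t$, $M_3(f_t)$ is locally bounded, and
\begin{equation}\label{eq-psi}
  \partial_t\psi(t,q)=G(t,q)\,L(t,q)\qquad\text{for all }q>0.
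\end{equation}
It is maximal if~$T=\infty$ or if~$M_2(f_t)$ is unbounded.
\end{definition}

The Cauchy problem is classical, see Section~\ref{sec-moments}. Equation~\eqref{model} has two scaling
invariances, which we remove by fixing two moments. For~$\nu\in\M$, let
\[s=\frac{M_3}{M_2},\qquad\Theta=\frac{M_3^2}{M_2^3},\]
and let~$\bar\nu$ be~$\Theta$ times the image of~$\nu$ under~$x\mapsto x/s$. For a density, this
means~$\bar\nu(x)=\Theta s\,\nu(sx)$. Then~$M_2(\bar\nu)=M_3(\bar\nu)=1$, and measures of~$\M$ with this
property will be called normalized.

\begin{definition}\label{def-profile}
A profile with exponent~$\tau=2+\rho$ is a normalized measure~$\Phi$ such that, for some~$\kappa>0$,
\begin{equation}\label{eq-profile}
  qG(q)-(1+\rho)\psi(q)=\kappa\,G(q)L(q)\qquad\text{for all }q>0.
\end{equation}
\end{definition}

This says exactly that~$s(t)^{-\tau}\Phi(x/s(t))$ solves~\eqref{eq-psi}
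when~$\kappa\dot s=s^{1+\lambda-\rho}$. Our first result is that this nonlinear eigenvalue problem has a
single solution.

\begin{theorem}\label{thm-profile}
For every~$\lambda\in(0,1)$, there is exactly one pair~$(\Phi,\tau)$ such that~$\Phi$ is a profile with
exponent~$\tau$.
\end{theorem}

\bigskip

Next, we introduce the distance. The function~$\psi$ is an increasing bijection of~$(0,\infty)$, so we
may use~$u=\psi(q)$ as a variable. We write~$q(u)$ for the inverse function and~$g(u)=G(q(u))$.
Since~$q'(u)=1/g(u)$, the function~$g$ determines~$\nu$. For normalized measures, we set
\begin{equation}\label{def-distance}
  d(\nu_1,\nu_2)=\int_0^\infty\Big|\log\frac{g_{\nu_1}(u)}{g_{\nu_2}(u)}\Big|\frac{\d u}{u^{1+\eps}},
  \qquad\eps=\frac{\lambda(1-\lambda)}8.
\end{equation}
We will see that this distance is finite. The estimate below is uniform over all solutions.

\begin{theorem}\label{thm-convergence}
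There is a constant~$C_\lambda$, depending only on~$\lambda$, such that every solution satisfies
\[d(\bar f_t,\Phi)\leqslant C_\lambda\Big(\frac{\Theta(0)}{\Theta(t)}\Big)^{\eps}\qquad\text{for all }t\in[0,T).\]
If the solution is maximal and has finite mass, then~$T<\infty$, $\Theta(t)\to\infty$,
and~$x^2\bar f_t\to x^2\Phi$ narrowly as~$t\to T$.
\end{theorem}

\bigskip

We do not have a formula for~$\tau$, but we can show that it never takes the constant-flux value.

\begin{theorem}\label{thm-exponent}
For every~$\lambda\in(0,1)$,
\[2<\tau\leqslant2+\frac{\lambda}{3-\lambda}<\frac{\gamma+3}2.\]
Moreover, there is~$c>0$ such that~$\int_x^\infty y\,\Phi(\d y)\sim c\,x^{2-\tau}$ as~$x\to0$.
\end{theorem}

Finally, we return to the original variables and identify the distribution at the gel point.

\begin{theorem}\label{thm-gel}
Let~$f$ be a maximal solution with finite mass. There are positive constants~$c_1,c_2,c_3$, depending
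on~$f_0$, such that, as~$t\to T$,
\[s(t)\sim c_1(T-t)^{-\frac1{\gamma+1-\tau}},\qquad\Theta(t)\sim c_2\,s(t)^{\tau-1}.\]
Furthermore, $xf_t$ converges narrowly to a measure~$xf_T$, and
\[\int_x^\infty y\,f_T(\d y)\sim c_3\,x^{2-\tau}\qquad\text{as }x\to\infty.\]
\end{theorem}

\begin{remark}
Theorems~\ref{thm-convergence} and~\ref{thm-gel} together give~\eqref{ansatz}, with an error in the
distance~$d$ bounded by a power of~$T-t$. Since~$M_2=s^2/\Theta$, the second moment blows up
like~$(T-t)^{-(3-\tau)/(\gamma+1-\tau)}$. Some condition on the tail of~$f_0$ is to be expected, since
for~$K=xy$ other profiles appear when~$M_3$ is infinite~\cite{MP}. We do not study the solution after
time~$T$, and the proofs use the particular form~\eqref{kernel} of the kernel.
\end{remark}

\section{General results}\label{sec-general}

\subsection{Laplace formulation, and Lagrangian variable}

For~$\nu\in\M$, we introduce the tilted moments~$\mu_p(q)=\int x^pe^{-qx}\nu(\d x)$. They
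satisfy~$\mu_p'=-\mu_{p+1}$, $G'=\mu_2$ and~$L'=\mu_{1+\lambda}$. Since~$G$ is increasing and concave
with~$G(0)=0$, we have
\begin{equation}\label{concavity}
  q\mu_2\leqslant G,\qquad\psi\leqslant qG\leqslant2\psi.
\end{equation}
We will also use the relations
\begin{gather}
  M_{1+\lambda}=\frac{\lambda}{\Gamma(1-\lambda)}\int_0^\infty G(z)\frac{\d z}{z^{1+\lambda}},\qquad
  \mu_{1+\lambda}(q)\leqslant C\int_q^\infty G(z)\frac{\d z}{z^{1+\lambda}},\label{bound-mu1}\\
  \mu_{2+\lambda}(q)\leqslant q^{-1-\lambda}G(q).\label{bound-mu2}
\end{gather}
They are linear in~$\nu$ and immediate for a Dirac mass, the last one
because~$y^{1+\lambda}\leqslant e^y-1$. Here and below, $C$ and~$c$ denote positive constants which may
change from line to line.

We now regard these quantities as functions of~$u$, so that~$\partial_u=G^{-1}\partial_q$. We define
\[Y(u)=\frac{G^2}{\mu_2},\qquad\omega(u)=\frac{G\mu_3}{\mu_2^2},\qquad
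  Z(u)=\frac{\mu_{3+\lambda}}{G\,\mu_{2+\lambda}},\]
where the right-hand sides are evaluated at~$q(u)$. A direct computation gives
\begin{equation}\label{eq-Y}
  \partial_u\log g=\frac1Y,\qquad\partial_uY=2+\omega,\qquad\partial_u(g^2)=2\mu_2.
\end{equation}
Hence~$g(u)\leqslant\sqrt{2M_2u}$. As~$u\to0$, we have~$g\sim\sqrt{2M_2u}$ and~$\omega\sim\sqrt{2\Theta u}$,
so that
\begin{equation}\label{expansion-Y}
  Y(u)=2u+\tfrac23\sqrt{2\Theta}\,u^{3/2}+o(u^{3/2}).
\end{equation}
If~$\nu$ is replaced by its image under~$x\mapsto bx$, then~$\psi(q)$ becomes~$\psi(bq)$. So~$g$ is
multiplied by~$b$, while~$Y$, $\omega$ and~$Z$ are unchanged.

\begin{proposition}\label{prop-lagrange}
Along a solution, with time derivatives taken at fixed~$u>0$, we have
\begin{equation}\label{eq-lagrange}
  \partial_t\log g=\mu_{1+\lambda},\qquad\partial_tY=YG\frac{\mu_{2+\lambda}}{\mu_2}>0,\qquad
  \partial_u\log\partial_tY=\frac{2\partial_uY-1}{Y}-Z.
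\end{equation}
\end{proposition}

\begin{proof}
By Definition~\ref{def-solution}, the functions~$G$, $L$ and~$\mu_p$ for~$p\geqslant1+\lambda$ are
continuous in~$(t,q)$ for~$q>0$. By~\eqref{eq-psi}, all the derivatives of~$\psi$ in~$q$ are therefore of
class~$C^1$ in~$(t,q)$. The same then holds for~$q(t,u)$, $g$ and~$Y$ in the variables~$(t,u)$.

Differentiating~$\psi(t,q(t,u))=u$ gives~$\partial_tq=-L$ and~$\partial_uq=1/g$.
Hence~$\partial_t(1/g)=-\mu_{1+\lambda}/g$, which is the first identity. Differentiating it in~$u$
gives~$\partial_t(1/Y)=-\mu_{2+\lambda}/G$, that is~$\partial_tY=Y^2\mu_{2+\lambda}/G$. This is the second
identity, and its logarithmic derivative in~$u$ is the third one.
\end{proof}

\subsection{Evolution of moments}\label{sec-moments}

Our kernel satisfies~$K\leqslant2(1+x)(1+y)$. For such kernels, and
when~$\int(1+x^2)f_0(\d x)<\infty$, Norris~\cite[Theorem~2.1]{Nor} proved that there is a unique maximal
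weak solution with~$M_2$ locally integrable in time. It conserves mass, and its lifespan is at
least~$c/\int(1+x)^2f_0(\d x)$. Well-posedness without the assumption~$M_0<\infty$ is treated
in~\cite{FL06}.

Moments of integer order~$k\geqslant2$ which are initially finite remain locally bounded. Indeed,
for~$\phi(x)=x\,x_N^{k-1}$ with~$x_N=\min(x,N)$, we have
\[\phi(x+y)-\phi(x)-\phi(y)\leqslant(x_N+y_N)^k-x_N^k-y_N^k.\]
This gives a linear Gr\"onwall inequality for~$\int\phi f_t$, uniformly in~$N$, whose coefficients
involve only~$M_0$, $M_2$ and moments of order at most~$k-1$. Thus, when~$M_3(f_0)<\infty$, this solution is
a maximal solution in the sense of Definition~\ref{def-solution}.

The only solution whose existence is used in the proofs is the \emph{monodisperse solution}~$F$, which
is the maximal solution with~$F_0=\delta_1$. All its moments are locally bounded. For~$n>0$, the
family~$(nF_{nt})_t$ is a maximal solution issued from~$n\delta_1$.

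\begin{proposition}\label{prop-moments}
Along any solution, $M_1\in(0,\infty]$ is constant and
\begin{equation}\label{eq-moments}
  \dot M_2=2M_2M_{1+\lambda},\qquad\dot M_3=3M_3M_{1+\lambda}+3M_2M_{2+\lambda},\qquad
  \frac{\dot\Theta}{\Theta}=\frac{6M_2M_{2+\lambda}}{M_3}.
\end{equation}
If~$M_4$ is locally bounded, then~$\dot M_4=4M_4M_{1+\lambda}+6M_3M_{2+\lambda}+4M_2M_{3+\lambda}$.
If the solution is maximal and has finite mass, then~$T<\infty$ and~$\Theta(t)\to\infty$ as~$t\to T$.
\end{proposition}

\begin{proof}
We have~$M_1=\lim_{u\to\infty}g(t,u)$. In the first identity of~\eqref{eq-lagrange}, the right-hand side
is bounded by~$M_{1+\lambda}$ and tends to~$0$ as~$u\to\infty$. So~$M_1$ is constant. The equations
for~$M_2$, $M_3$ and~$M_4$ follow by integrating~\eqref{eq-psi} in time and identifying the Taylor
coefficients at~$q=0$. The equation for~$\Theta$ is a consequence.

Integrating~\eqref{eq-psi} against~$q^{-2-\lambda}\d q$, we obtain
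\[\dot M_{1+\lambda}=\frac12\iint K(x,y)\big[(x+y)^{1+\lambda}-x^{1+\lambda}-y^{1+\lambda}\big]f_t(\d x)f_t(\d y).\]
The quotient of the integrand by~$(xy)^{1+\lambda}$ is a positive continuous function of~$x/y$, which
tends to~$1+\lambda$ at~$0$ and at infinity. Hence~$\dot M_{1+\lambda}\geqslant cM_{1+\lambda}^2$,
and~$T<\infty$. For a maximal solution, the increasing function~$M_2$ then tends to infinity. Finally, the
inequality~$M_1M_3\geqslant M_2^2$ gives~$\Theta\geqslant M_2/M_1^2$.
\end{proof}

\subsection{Normalized moments, and rescaled solution}

Since~$\Theta$ is increasing, we can use~$\theta=\log(\Theta(t)/\Theta(0))$ as a time variable. From now
on, $\bar f_\theta$ denotes the normalized solution at time~$\theta$, and a bar marks the functions
attached to it. We have
\begin{equation}\label{scalings}
  \bar\psi(q)=\Theta\,\psi(q/s),\qquad\bar g(u)=\frac\Theta s\,g(u/\Theta),\qquad\bar Y(u)=\Theta\,Y(u/\Theta).
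\end{equation}
We set~$m_p=M_p(\bar f_\theta)=\Theta s^{-p}M_p$, and we introduce the ratio
\[r=\frac{m_{1+\lambda}}{3m_{2+\lambda}}.\]
Proposition~\ref{prop-moments} and~\eqref{eq-psi} then become
\begin{gather}
  \frac{\d\theta}{\d t}=\frac{6s^{1+\lambda}m_{2+\lambda}}{\Theta},\qquad
  \frac{\d\log s}{\d\theta}=\frac{1+r}2,\qquad\frac{\d\log m_1}{\d\theta}=\frac{1-r}2,\label{eq-clock}\\
  \partial_\theta\bar\psi=\bar\psi-\frac{1+r}2\,q\bar G+\frac{\bar G\,\bar L}{6m_{2+\lambda}},\label{eq-rescaled}
\end{gather}
the equation for~$m_1$ being valid when the mass is finite.

For a profile, the terms of order~$q^2$ and~$q^3$ in~\eqref{eq-profile} give
\begin{equation}\label{profile-relations}
  \kappa M_{1+\lambda}=\frac{1-\rho}2,\qquad\kappa M_{2+\lambda}=\frac{1+\rho}6,\qquad
  \text{hence}\quad|\rho|<1\quad\text{and}\quad r=\frac{1-\rho}{1+\rho}.
\end{equation}
Thus profiles are exactly the normalized stationary solutions of~\eqref{eq-rescaled}. The self-similar
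solution generated by a profile has~$\Theta=s^{1+\rho}$, and it is defined for all~$\theta\geqslant0$.

\section{Comparison with the monodisperse solution}\label{sec-comparison}

\subsection{Inequalities at a fixed time}

We start with a lemma which converts an inequality between transforms into inequalities between
fractional moments, with alternating signs.

\begin{lemma}\label{lemma-signs}
Let~$j\geqslant-1$ be an integer. Let~$\pi_1,\pi_2$ be finite nonnegative measures on~$(0,\infty)$ with
finite moments of order~$j+\lambda$, and with the same moments of orders~$0,\dots,j$. Suppose that
\[h(z):=\int\frac{1-e^{-zx}}x\,(\pi_1-\pi_2)(\d x)\geqslant0\qquad\text{for all }z>0.\]
Then~$(-1)^{j+1}\int x^{j+\lambda}(\pi_1-\pi_2)(\d x)\geqslant0$, with strict inequality if~$h\not\equiv0$.
\end{lemma}

\begin{proof}
For~$p=j+1+\lambda$, we have
\[x^p=\frac1{\Gamma(-p)}\int_0^\infty\Big(e^{-zx}-\sum_{i=0}^{j+1}\frac{(-zx)^i}{i!}\Big)\frac{\d z}{z^{1+p}},\]
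and the integrand has a constant sign. We divide by~$x$, integrate against~$\pi_1$ and~$\pi_2$, and
subtract. The terms with~$i\geqslant1$ cancel, and we obtain
\[\int x^{j+\lambda}(\pi_1-\pi_2)(\d x)=-\frac1{\Gamma(-p)}\int_0^\infty h(z)\frac{\d z}{z^{1+p}}.\]
The sign of~$\Gamma(-p)$ is~$(-1)^j$.
\end{proof}

In the next three statements, the indices~$1$ and~$2$ refer to two measures~$\nu_1,\nu_2\in\M$.

\begin{lemma}\label{lemma-gG}
Let~$u_0\geqslant0$ and~$q_i=q_{\nu_i}(u_0)$. If~$g_1\geqslant g_2$ on~$[u_0,\infty)$,
then~$G_1(q_1+z)\geqslant G_2(q_2+z)$ for all~$z\geqslant0$.
\end{lemma}

\begin{proof}
Since~$q_{\nu_i}(u)-q_i=\int_{u_0}^u\d v/g_i(v)$, we have~$\psi_1(q_1+z)\geqslant\psi_2(q_2+z)$. It remains
to use~$G_i=g_i\circ\psi_i$ and the fact that~$g_2$ is increasing.
\end{proof}

For normalized measures, we write~$\nu_1\succeq\nu_2$ when~$Y_1\leqslant Y_2$ on~$(0,\infty)$.

\begin{lemma}\label{lemma-order}
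If~$\nu_1\succeq\nu_2$, then~$g_1/g_2$ is nondecreasing, $g_1\geqslant g_2$ and~$G_1\geqslant G_2$. Moreover,
\[M_{1+\lambda}(\nu_1)\geqslant M_{1+\lambda}(\nu_2),\qquad M_{2+\lambda}(\nu_1)\leqslant M_{2+\lambda}(\nu_2).\]
\end{lemma}

\begin{proof}
By~\eqref{eq-Y}, $g_1/g_2$ is nondecreasing, and it tends to~$1$ as~$u\to0$. We then apply
Lemma~\ref{lemma-gG} with~$u_0=0$, and Lemma~\ref{lemma-signs} with~$\pi_i=x^2\nu_i$ and~$j=-1,0$.
\end{proof}

The following lemma is the core of the comparison principle. It shows that the nonlocal term~$Z$
in~\eqref{eq-lagrange} has the right sign at a point of tangency, using only information to the right
of this point.

\begin{lemma}\label{lemma-touch}
Let~$u_0>0$. Suppose that~$Y_1\leqslant Y_2$ and~$Y_1\not\equiv Y_2$ on~$[u_0,\infty)$, and
that~$Y_1(u_0)=Y_2(u_0)$ and~$Y_1'(u_0)=Y_2'(u_0)$. Then~$Z_1(u_0)>Z_2(u_0)$.
\end{lemma}

\begin{proof}
Dilating~$\nu_1$ changes neither~$Y_1$ nor~$Z_1$, so we may assume that~$g_1(u_0)=g_2(u_0)$.
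Let~$q_i=q_{\nu_i}(u_0)$ and~$\pi_i=x^2e^{-q_ix}\nu_i$. Since~$G$, $Y$ and~$\omega$ agree at~$u_0$, so
do~$\mu_2$ and~$\mu_3$. This means that~$\pi_1$ and~$\pi_2$ have the same moments of orders~$0$ and~$1$.

By~\eqref{eq-Y}, we have~$g_1\geqslant g_2$ on~$[u_0,\infty)$. The function~$h$ of Lemma~\ref{lemma-signs}
is~$G_1(q_1+z)-G_2(q_2+z)$, which is nonnegative by Lemma~\ref{lemma-gG}. If it vanished identically, we
would have~$\psi_1(q_1+\cdot)=\psi_2(q_2+\cdot)$, hence~$Y_1\equiv Y_2$ on~$[u_0,\infty)$.
Lemma~\ref{lemma-signs} with~$j=0$ and~$j=1$ therefore shows that, at~$u_0$, the moment~$\mu_{2+\lambda}$ is
strictly smaller for~$\nu_1$ and the moment~$\mu_{3+\lambda}$ is strictly larger.
\end{proof}

We now show that Dirac masses are extremal. Let~$Y^{(n)}$ be the function~$Y$ of the measure~$n\delta_1$,
for which~$\Theta=1/n$. It is given by
\begin{equation}\label{Y-dirac}
  u=n(e^{-q}-1+q),\qquad Y^{(n)}=n(e^q-1)(1-e^{-q}),\qquad\omega=e^q-1.
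\end{equation}
In particular, $\log Y^{(n)}(u)\sim u/n$ as~$u\to\infty$.

\begin{lemma}\label{lemma-dirac}
Let~$\nu\in\M$ and~$n>0$. If~$Y_\nu(u)=Y^{(n)}(u)$ for some~$u>0$, then
either~$\partial_uY_\nu(u)<\partial_uY^{(n)}(u)$ or~$Y_\nu\equiv Y^{(n)}$. Consequently,
if~$n\Theta(\nu)<1$, then~$Y_\nu<Y^{(n)}$ on~$(0,\infty)$.
\end{lemma}

\begin{proof}
We evaluate~$G,\mu_2,\mu_3$ at~$q=q_\nu(u)$, and we set~$a=\mu_3/\mu_2$. By Jensen's
inequality, $\mu_2(q-z)\geqslant\mu_2e^{az}$ for~$0\leqslant z\leqslant q$. Therefore
\[0\leqslant G(q-z)\leqslant G-\frac{\mu_2}a(e^{az}-1).\]
The right-hand side vanishes at~$z_0=a^{-1}\log(1+\omega)$, so~$q\leqslant z_0$. Integrating in~$z$, we get
\[u\leqslant\frac{\mu_2}{a^2}\big[(1+\omega)\log(1+\omega)-\omega\big].\]
Since~$Y=\mu_2\omega^2/a^2$, this reads
\[\frac uY\leqslant\Sigma(\omega):=\frac{(1+\omega)\log(1+\omega)-\omega}{\omega^2}
  =\int_0^1\frac{1-\xi}{1+\omega\xi}\,\d\xi,\]
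with equality if and only if~$\nu$ is a multiple of a Dirac mass.

The function~$\Sigma$ is decreasing. So, at a point where~$Y_\nu=Y^{(n)}$, the value
of~$\omega=\partial_uY-2$ is strictly smaller for~$\nu$, unless~$\nu=n'\delta_b$. In the latter case, the
two values of~$\omega$ are equal, so~$n'=n$ by~\eqref{Y-dirac}, and~$Y_\nu\equiv Y^{(n)}$.

If~$n\Theta(\nu)<1$, then~$Y^{(n)}-Y_\nu$ is positive near~$0$ by~\eqref{expansion-Y}. At a first zero its
derivative would be nonpositive, which we have just excluded.
\end{proof}

\subsection{Propagation of the comparison}

\begin{proposition}\label{prop-comparison}
For every solution~$f$, and whenever~$\bar f_\theta$ is defined, we have
\[\bar f_\theta\succeq\bar F_{\theta'}\qquad\text{for }0\leqslant\theta'\leqslant\theta.\]
\end{proposition}

\begin{proof}
Fix~$n>0$ such that~$n\Theta(f_0)<1$. Let~$Y_1$ be associated with~$f$, and~$Y_2$ with the
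solution~$(nF_{nt})_t$. We compare them at two independent times, by setting
\[D(t_1,t_2,u)=Y_2(t_2,u)-Y_1(t_1,u),\qquad(t_1,t_2)\in[0,T_1]\times[0,T_2],\quad u>0,\]
where~$T_1,T_2$ are any times smaller than the respective lifespans. By~\eqref{eq-lagrange}, we
have~$\partial_{t_1}D<0<\partial_{t_2}D$. We call a point \emph{bad} if~$D=0$
and~$\partial_uD\leqslant0$ there, and we claim that there is no bad point.

\medskip
\emph{Step 1: the boundaries.} By Lemma~\ref{lemma-dirac}, $D(0,t_2,u)\geqslant D(0,0,u)>0$. So there is no
bad point with~$t_1=0$.

Next, $\mu_{2+\lambda}/\mu_2$ is nonincreasing in~$q$, being the mean of~$x^\lambda$ under a measure tilted
by~$e^{-qx}$. Hence~\eqref{eq-lagrange} gives
\[\partial_t\log Y_1\leqslant\sqrt{2M_2u}\,\frac{M_{2+\lambda}}{M_2}\leqslant C\sqrt u\qquad\text{on }[0,T_1].\]
Choose~$n'$ with~$n<n'<1/\Theta(f_0)$. By Lemma~\ref{lemma-dirac}, we
have~$Y_1(t_1,u)\leqslant Y^{(n')}(u)e^{C\sqrt u}$, whereas~$Y_2(t_2,u)\geqslant Y^{(n)}(u)$. Since~$1/n'<1/n$,
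there is~$u_1$ such that~$D>0$ for~$u\geqslant u_1$, uniformly in~$(t_1,t_2)$.

In particular, $D(t_1,0,\cdot)\not\equiv0$. So Lemma~\ref{lemma-dirac} shows that there is no bad point
with~$t_2=0$.

\medskip
\emph{Step 2: the rightmost bad points.} Suppose that there is a bad point. The set of bad points is
relatively closed and contained in~$\{u<u_1\}$, so~$u$ attains a maximum~$u_0$ on it.
Let~$(t_1,t_2,u_0)$ be any bad point at this level. By Step~1, $t_1$ and~$t_2$ are positive.

We show that~$D(t_1,t_2,\cdot)\geqslant0$ on~$[u_0,\infty)$. Suppose that~$D(t_1,t_2,u_2)<0$ for
some~$u_2>u_0$. For~$t_1'$ slightly smaller than~$t_1$, we then have
\[D(t_1',t_2,u_0)>0>D(t_1',t_2,u_2).\]
The first zero of~$D(t_1',t_2,\cdot)$ after~$u_0$ is a bad point, which contradicts the maximality
of~$u_0$. It follows that~$\partial_uD=0$ at every bad point of level~$u_0$.

\medskip
\emph{Step 3: conclusion of the claim.} Near~$(t_1,t_2)$, the set~$\{D(\cdot,\cdot,u_0)=0\}$ is a~$C^1$
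curve with tangent vector~$(1/\partial_tY_1,1/\partial_tY_2)$. Both components are positive. The
derivative of~$\partial_uD$ in this direction is
\[\partial_u\log\partial_tY_2-\partial_u\log\partial_tY_1=Z_1(t_1,u_0)-Z_2(t_2,u_0),\]
by~\eqref{eq-lagrange} and because~$D=\partial_uD=0$. It is positive by Lemma~\ref{lemma-touch}. Moving
slightly backward along the curve, we find a point of level~$u_0$ where~$D=0$ and~$\partial_uD<0$. This
contradicts Step~2, and the claim is proved.

\medskip
\emph{Step 4: matching the values of~$\Theta$.} If~$\Theta(nF_{nt_2})>\Theta(f_{t_1})$, then~$D(t_1,t_2,\cdot)$
is positive near~$0$ by~\eqref{expansion-Y}. It is then positive everywhere, since a first zero would be
bad. By continuity in~$t_2$, we get~$D\geqslant0$ when the two values of~$\Theta$ are equal.

Given~$\theta'<\theta$, we take~$n=e^{\theta'-\theta}/\Theta(f_0)$. The solution~$f$ at time~$\theta$ and the
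solution issued from~$n\delta_1$ at time~$\theta'$ then have the same value of~$\Theta$.
By~\eqref{scalings}, this gives~$\bar f_\theta\succeq\bar F_{\theta'}$. The case~$\theta'=\theta>0$ follows by
continuity. The case~$\theta=0$ follows from Lemma~\ref{lemma-dirac} by letting~$n$ increase
to~$1/\Theta(f_0)$.
\end{proof}

\subsection{Normalized moments of the monodisperse solution}

Taking~$f=F$ in Proposition~\ref{prop-comparison}, we see that~$\bar F_\theta$ is monotone in~$\theta$.
Two bounds on its moments will prevent its limit from being degenerate. We use the superscript~$F$ for
the quantities attached to~$\bar F_\theta$.

\begin{proposition}\label{prop-existence}
There is a profile~$\Phi$, with~$\rho\geqslant0$ and~$M_4(\Phi)\leqslant3$, such that~$\bar g^F$ increases
to~$g_\Phi$ and~$r^F$ increases to~$r_*=\frac{1-\rho}{1+\rho}$ as~$\theta\to\infty$.
\end{proposition}

\begin{proof}
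By Lemma~\ref{lemma-order}, the quantities~$\bar g^F$, $\bar G^F$ and~$r^F$ are nondecreasing in~$\theta$.
Since~$m_1m_3\geqslant m_2^2$, we have~$m_1^F\geqslant1$ for all~$\theta$. The last equation
of~\eqref{eq-clock} then forces~$r_*:=\lim r^F\leqslant1$. By H\"older's inequality, $m_{2+\lambda}\leqslant1$,
and therefore~$m_{1+\lambda}^F\leqslant3$.

By Proposition~\ref{prop-moments}, the ratio~$m_4=M_2M_4/M_3^2$ satisfies
\[\frac{\d m_4}{\d\theta}=1-m_4+\frac23\,\frac{m_{3+\lambda}}{m_{2+\lambda}}\leqslant1-\frac{m_4}3,\]
because~$m_{3+\lambda}/m_{2+\lambda}\leqslant m_4/m_3$ by log-convexity of the moments. Since~$m_4^F(0)=1$, we
get~$m_4^F\leqslant3$.

The probability measures~$x^2\bar F_\theta$ thus have bounded moments of orders~$\lambda-1$ and~$2$. They
are tight on~$(0,\infty)$, and their limit points are determined by the monotone limit of~$\bar G^F$. So
they converge narrowly to a measure~$x^2\Phi$, where~$\Phi$ is normalized and~$M_4(\Phi)\leqslant3$.
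Moreover, $m_{2+\lambda}^F\to M_{2+\lambda}(\Phi)$, and~$m_{1+\lambda}^F\to M_{1+\lambda}(\Phi)$ by monotone
convergence in~\eqref{bound-mu1}. Hence~$x^{1+\lambda}\bar F_\theta$ converges narrowly as well, and~$\bar\psi$,
$\bar G$, $\bar L$, $\bar g$ converge to the corresponding functions of~$\Phi$.

We integrate~\eqref{eq-rescaled} over~$[\theta,\theta+1]$ and let~$\theta\to\infty$. This shows that~$\Phi$ is
stationary. It is therefore a profile, and~$\rho\geqslant0$ because~$r_*\leqslant1$.
\end{proof}

\section{Convergence to the self-similar profile}\label{sec-convergence}

We now prove Theorems~\ref{thm-profile} and~\ref{thm-convergence}. For ordered measures, the
distance~$d$ is the difference of two values of a single functional~$H$. The growth of~$H$ along a
solution is given by a second functional~$I$. We show that~$I$ is monotone for the order, so that the
distance does not grow before rescaling. The homogeneity of the weight in~\eqref{def-distance} then
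produces the decay.

For~$\nu\in\M$, we define the nonnegative quantities
\[H(\nu)=\int_0^\infty\log\frac{\sqrt{2M_2u}}{g(u)}\,\frac{\d u}{u^{1+\eps}},\qquad
  I(\nu)=\int_0^\infty\mu_{2+\lambda}(q)\,\psi(q)^{-\eps}\,\d q.\]
The second one is finite, since~$2\eps<1$ and~$\int_0^\infty\mu_{2+\lambda}\,\d q=M_{1+\lambda}$. For~$\nu=\delta_1$,
the logarithm in~$H$ is~$O(\sqrt u)$ at~$0$ and~$O(\log u)$ at infinity, so~$H(\delta_1)<\infty$. Every
normalized measure satisfies~$\nu\succeq\delta_1$ by Lemma~\ref{lemma-dirac},
hence~$H(\nu)\leqslant H(\delta_1)$. In particular, $d$ is finite, and
\begin{equation}\label{d-H}
  d(\nu_1,\nu_2)=H(\nu_2)-H(\nu_1)\qquad\text{when }\nu_1\succeq\nu_2.
\end{equation}

\begin{lemma}\label{lemma-I}
If~$\nu_0,\nu_1\in\M$ and~$G_1\geqslant G_0$, then~$I(\nu_1)\geqslant I(\nu_0)$.
\end{lemma}

\begin{proof}
Let~$h=G_1-G_0\geqslant0$ and~$\nu_\eta=(1-\eta)\nu_0+\eta\nu_1$. By dominated convergence, $I(\nu_\eta)$ is
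continuous on~$[0,1]$ and differentiable on~$(0,1)$. Fix~$\eta\in(0,1)$, let~$\psi,G,\mu_p$ refer
to~$\nu_\eta$, and set~$\Pi=\psi^{-\eps}$. Then~$\frac{\d}{\d\eta}I(\nu_\eta)=J_1-J_2$, with
\[J_1=\int_0^\infty\big(\m_{}\big)\]
```

That LaTeX breaks off inside the proof of Lemma 4.1. Replace everything from the line beginning `\[J_1=` with the following continuation.

```latex
\[J_1=\int_0^\infty\big(\mu_{2+\lambda}^{\nu_1}-\mu_{2+\lambda}^{\nu_0}\big)\Pi\,\d q,\qquad
  J_2=\eps\int_0^\infty h(z)\int_z^\infty\frac{\mu_{2+\lambda}(q)}{\psi(q)}\,\Pi(q)\,\d q\,\d z.\]
By~\eqref{concavity} and~\eqref{bound-mu2}, we have~$\mu_{2+\lambda}/\psi\leqslant2q^{-2-\lambda}$. Since~$\Pi$ is
decreasing, this gives
\begin{equation}\label{est-J2}
  J_2\leqslant2\eps\int_0^\infty h(z)\,\Pi(z)\frac{\d z}{z^{1+\lambda}}.
\end{equation}

To treat~$J_1$, we introduce the fractional integral
\[R(z)=\frac1{\Gamma(1-\lambda)}\int_0^z\frac{\Pi(q)}{(z-q)^\lambda}\,\d q
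  =\frac{z^{1-\lambda}}{\Gamma(1-\lambda)}\int_0^1\frac{\Pi(z\xi)}{(1-\xi)^\lambda}\,\d\xi.\]
By~\eqref{concavity}, both~$|q\Pi'|$ and~$|q^2\Pi''|$ are bounded by~$C\Pi$,
and~$\Pi(z\xi)\leqslant\xi^{-2\eps}\Pi(z)$ for~$0<\xi\leqslant1$. We may therefore differentiate under the
integral sign:
\[R''(z)=\frac{z^{-1-\lambda}}{\Gamma(1-\lambda)}\int_0^1
  \Big[-\lambda(1-\lambda)\Pi+2(1-\lambda)q\Pi'+q^2\Pi''\Big]_{q=z\xi}\frac{\d\xi}{(1-\xi)^\lambda}.\]
Here~$\Pi'\leqslant0$ and
\[q^2\Pi''\leqslant\eps(1+\eps)\Big(\frac{qG}\psi\Big)^2\Pi\leqslant4\eps(1+\eps)\Pi.\]
Since~$\lambda(1-\lambda)=8\eps$ and~$\eps\leqslant\frac1{32}$, the bracket is at
most~$-3\eps\Pi(z\xi)\leqslant-3\eps\Pi(z)$. Using~$\Gamma(2-\lambda)\leqslant1$, we obtain
\begin{equation}\label{est-R}
  -R''(z)\geqslant3\eps\,z^{-1-\lambda}\,\Pi(z).
\end{equation}

The Laplace transform of~$R$ at~$x>0$ is~$x^{\lambda-1}$ times that of~$\Pi$. Two integrations by parts give
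\[\int_0^\infty x^{1+\lambda}e^{-qx}\Pi(q)\,\d q=\int_0^\infty x^2e^{-zx}R(z)\,\d z
  =\int_0^\infty(1-e^{-zx})\big(-R''(z)\big)\,\d z.\]
The boundary terms vanish because~$R$ and~$zR'$ are~$O(z^{1-\lambda-2\eps})$ at~$0$,
with~$2\eps<1-\lambda$, and because~$R'=O(z^{-\lambda})$ at infinity. We integrate this identity
against~$x\nu_1$ and~$x\nu_0$, using Tonelli's theorem, and subtract. This
yields~$J_1=\int_0^\infty h\,(-R'')\,\d z$. By~\eqref{est-J2} and~\eqref{est-R}, we conclude
that~$J_1\geqslant J_2$.
\end{proof}

\begin{proposition}\label{prop-decay}
For every solution~$f$, we have
\[d(\bar f_\theta,\bar F_\theta)\leqslant e^{-\eps\theta}d(\bar f_0,\delta_1)\leqslant e^{-\eps\theta}H(\delta_1).\]
\end{proposition}

\begin{proof}
By~\eqref{eq-lagrange} and~\eqref{eq-moments},
\[\partial_t\log\frac{\sqrt{2M_2u}}{g(t,u)}=M_{1+\lambda}-\mu_{1+\lambda}\big(t,q(t,u)\big)
  =\int_0^{q(t,u)}\mu_{2+\lambda}(t,q)\,\d q.\]
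Integrating against~$u^{-1-\eps}\d u$, we get~$H(f_t)=H(f_0)+\frac1\eps\int_0^tI(f_{t'})\,\d t'$.
By~\eqref{scalings}, we have~$H(\nu)=\Theta^\eps H(\bar\nu)$ and~$I(\nu)=\Theta^{\eps-1}s^{1+\lambda}I(\bar\nu)$.
With~\eqref{eq-clock}, this gives
\[e^{\eps\theta}H(\bar f_\theta)=H(\bar f_0)+\frac1{6\eps}\int_0^\theta e^{\eps\theta'}
  \frac{I(\bar f_{\theta'})}{M_{2+\lambda}(\bar f_{\theta'})}\,\d\theta'.\]
The same identity holds for~$F$. By Proposition~\ref{prop-comparison}, we
have~$\bar f_{\theta'}\succeq\bar F_{\theta'}$. By Lemmas~\ref{lemma-order} and~\ref{lemma-I}, the integrand
for~$f$ is therefore at least the integrand for~$F$. We subtract the two identities and use~\eqref{d-H}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-profile} and~\ref{thm-convergence}]
Let~$\Phi$ be the profile of Proposition~\ref{prop-existence}. Applying Proposition~\ref{prop-decay} to the
solution~$F$ restarted at time~$\theta_1$, we
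get~$d(\bar F_{\theta+\theta_1},\bar F_\theta)\leqslant e^{-\eps\theta}H(\delta_1)$. By monotone convergence
as~$\theta_1\to\infty$, the same bound holds for~$d(\Phi,\bar F_\theta)$. Hence every solution satisfies
\[d(\bar f_\theta,\Phi)\leqslant2H(\delta_1)\,e^{-\eps\theta},\]
which is the estimate of Theorem~\ref{thm-convergence}.

Any profile~$\Phi'$ generates a solution with~$\bar f_\theta=\Phi'$ for all~$\theta\geqslant0$.
So~$\Phi'=\Phi$. The exponent is then fixed by~\eqref{profile-relations}, and
Theorem~\ref{thm-profile} is proved.

For a maximal solution with finite mass, Proposition~\ref{prop-moments} gives~$T<\infty$
and~$\theta\to\infty$. The functions~$\bar g$ are increasing and~$g_\Phi$ is continuous, so convergence
for~$d$ implies that~$\bar g\to g_\Phi$ pointwise. Since~$\bar g\geqslant g_{\delta_1}$, dominated convergence
gives~$\bar q(u)=\int_0^u\d v/\bar g(v)\to q_\Phi(u)$. Hence~$\bar\psi\to\psi_\Phi$, and by convexity
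of~$\bar\psi$ and concavity of~$\bar G$, the first two derivatives converge too. Finally, $\bar\psi''$ is the
Laplace transform of the probability measure~$x^2\bar f_\theta$, which therefore converges narrowly
to~$x^2\Phi$.
\end{proof}

\section{The exponent at the gel point}\label{sec-exponent}

We use two classical results on regular variation: the monotone density theorem and Karamata's Tauberian
theorem~\cite[Section~1.7]{BGT}. They have the following consequence. Let~$0<\rho<1$ and~$A>0$.
If~$G_\nu(q)\sim Aq^\rho$ as~$q\to\infty$ (resp.~$q\to0$), then
\begin{equation}\label{tauberian}
  \int_x^\infty y\,\nu(\d y)\sim\frac A{\Gamma(1-\rho)}\,x^{-\rho}\qquad\text{as }x\to0\text{ (resp.~}x\to\infty).
\end{equation}
Indeed, the left-hand side is a monotone function of~$x$, whose Laplace transform is~$G_\nu(q)/q$.

\subsection{Bounds on the exponent}

In this subsection, all functions refer to~$\Phi$. We already know that~$0\leqslant\rho<1$.
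Setting~$E(q)=q-\kappa L(q)$, we write~\eqref{eq-profile} as
\begin{equation}\label{eq-E}
  E\,\psi'=(1+\rho)\psi,\qquad\text{that is}\qquad\frac{q\psi'}{\psi}=\frac{1+\rho}{1-\kappa L/q}.
\end{equation}
Since~$L/q\to0$ as~$q\to\infty$, the functions~$\psi$ and~$G$ are regularly varying at infinity, with
indices~$1+\rho$ and~$\rho$. If~$\rho<\lambda$, then~\eqref{bound-mu1} shows that~$\mu_{1+\lambda}$
and~$L/q$ are~$O(q^{-a})$ for some~$a>0$. Integrating~\eqref{eq-E}, we find in that case a
constant~$A>0$ such that
\begin{equation}\label{G-infinity}
  G(q)\sim Aq^\rho\qquad\text{as }q\to\infty.
\end{equation}

\begin{lemma}\label{lemma-positive}
We have~$\rho>0$.
\end{lemma}

\begin{proof}
Suppose that~$\rho=0$. By~\eqref{G-infinity}, the mass~$M_1$ is finite. Differentiating~$E=\psi/G$
gives~$\psi\mu_2=\kappa G^2\mu_{1+\lambda}$. By~\eqref{concavity} and H\"older's inequality,
\[\mu_2\leqslant\frac{2\kappa M_1}q\,\mu_1^{1-\lambda}\mu_2^\lambda,\qquad\text{hence}\qquad
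  -\frac{\mu_1'}{\mu_1}=\frac{\mu_2}{\mu_1}\leqslant Cq^{-\frac1{1-\lambda}}.\]
The right-hand side is integrable at infinity, which contradicts the fact that~$\mu_1(q)\to0$.
\end{proof}

The upper bound comes from a minimum principle for the ratio
\[\chi(q)=\frac{\mu_2\mu_4}{\mu_3^2},\]
which is constant when~$x^2\Phi$ is a Gamma distribution.

\begin{lemma}\label{lemma-chi}
Let~$k_0=\frac32-\lambda$. If~$\rho>\lambda-\frac12$, then~$\chi\geqslant1+1/k_0$ on~$[0,\infty)$.
\end{lemma}

\begin{proof}
We differentiate~\eqref{eq-E} two, three and four times, and divide by~$\psi''$, $\psi'''$
and~$\psi^{(4)}$ respectively. Since~$E''=\kappa\mu_{2+\lambda}$, we obtain
\begin{align*}
  1+\rho&=E(\log\mu_2)'+2E'+\kappa G\frac{\mu_{2+\lambda}}{\mu_2},\\
  1+\rho&=E(\log\mu_3)'+3E'-3\kappa\frac{\mu_2\mu_{2+\lambda}}{\mu_3}+\kappa G\frac{\mu_{3+\lambda}}{\mu_3},\\
  1+\rho&=E(\log\mu_4)'+4E'-6\kappa\frac{\mu_3\mu_{2+\lambda}}{\mu_4}
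          -4\kappa\frac{\mu_2\mu_{3+\lambda}}{\mu_4}+\kappa G\frac{\mu_{4+\lambda}}{\mu_4}.
\end{align*}
Adding the first and third lines and subtracting twice the second, we get
\begin{equation}\label{eq-chi}
  E\,(\log\chi)'=\kappa\,(A_1+GA_2),
\end{equation}
where
\[A_1=4\frac{\mu_2}{\mu_4}\mu_{3+\lambda}-6\Big(\frac{\mu_2}{\mu_3}-\frac{\mu_3}{\mu_4}\Big)\mu_{2+\lambda},\qquad
  A_2=2\frac{\mu_{3+\lambda}}{\mu_3}-\frac{\mu_{2+\lambda}}{\mu_2}-\frac{\mu_{4+\lambda}}{\mu_4}.\]
Since~$M_4<\infty$, the function~$\chi$ is continuous on~$[0,\infty)$, and both~$q\mu_5$ and~$q\mu_{4+\lambda}$
tend to~$0$ as~$q\to0$. As~$E$ and~$G$ are~$O(q)$, passing to the limit in~\eqref{eq-chi}
gives~$A_1(0)=0$.

By Lemma~\ref{lemma-positive}, $\Phi$ has infinite mass, so it is not a multiple of a Dirac mass
and~$\chi>1$. By the monotone density theorem, as~$q\to\infty$,
\[\mu_2\sim\frac{\rho G}q,\qquad\mu_3\sim\frac{(1-\rho)\mu_2}q,\qquad\mu_4\sim\frac{(2-\rho)\mu_3}q.\]
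Thus~$\chi\to1+\frac1{1-\rho}$, which is larger than~$1+1/k_0$ by assumption.

Suppose that the conclusion fails. Then~$\chi$ attains its minimum at some~$q_0\geqslant0$, and this minimum
is~$1+1/k$ with~$k>k_0$. We have~$(\mu_2/\mu_3)'=\chi-1\geqslant1/k$. Setting~$b=k\mu_2(q_0)/\mu_3(q_0)$ and
integrating twice, we find
\begin{equation}\label{gamma-bound}
  \mu_2(q_0+z)\geqslant\mu_2(q_0)\,(1+z/b)^{-k}\qquad\text{for }z\geqslant0.
\end{equation}
The left-hand side is the Laplace transform of~$\pi_1=x^2e^{-q_0x}\Phi$. The right-hand side is that of
\[\pi_2=\mu_2(q_0)\frac{b^k}{\Gamma(k)}x^{k-1}e^{-bx}\,\d x.\]
These two measures have the same moments of orders~$0$, $1$ and~$2$, and~\eqref{gamma-bound} implies the
hypothesis of Lemma~\ref{lemma-signs}. So replacing~$\pi_1$ by~$\pi_2$ does not decrease~$\mu_{2+\lambda}$
and does not increase~$\mu_{3+\lambda}$. If~$q_0>0$, it does not decrease~$\mu_{4+\lambda}$ either.
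Hence~$A_1(q_0)$, and~$A_2(q_0)$ when~$q_0>0$, are at least their values for~$\pi_2$.

Up to positive factors, the values of~$A_1$ and~$A_2$ for~$\pi_2$ are respectively
\[4(k+\lambda)-6>0\]
and
\[2(k+\lambda)(k+1)-k(k+1)-(k+\lambda)(k+\lambda+1)=\lambda(1-\lambda)>0.\]
If~$q_0=0$, this contradicts~$A_1(0)=0$. If~$q_0>0$, it contradicts~\eqref{eq-chi},
since~$\chi'(q_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-exponent}]
Lemma~\ref{lemma-positive} gives~$\tau>2$. Since~$\lambda-\frac12<\frac\lambda{3-\lambda}$, we may assume for the
upper bound that~$\rho>\lambda-\frac12$. By Lemma~\ref{lemma-chi}, the inequality~\eqref{gamma-bound} then holds
with~$q_0=0$ and~$b=k=k_0$. We apply Lemma~\ref{lemma-signs} with~$j=-1$ and~$j=0$, which is possible
because~$k_0+\lambda-1=\frac12>0$. With~\eqref{profile-relations}, it gives
\[\frac{1-\rho}{1+\rho}=\frac{M_{1+\lambda}(\Phi)}{3M_{2+\lambda}(\Phi)}
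  \geqslant\frac{k_0\,\Gamma(k_0+\lambda-1)}{3\,\Gamma(k_0+\lambda)}=1-\frac{2\lambda}3.\]
This is equivalent to~$\rho\leqslant\frac\lambda{3-\lambda}$, and~$\frac\lambda{3-\lambda}<\frac\lambda2=\frac{\gamma+3}2-2$.
In particular~$\rho<\lambda$, so the last assertion follows from~\eqref{G-infinity} and~\eqref{tauberian}.
\end{proof}

\subsection{Asymptotics in the original variables}

By~\eqref{G-infinity} and the concavity of~$G_\Phi$, we have
\begin{equation}\label{bounds-Phi}
  G_\Phi(q)\leqslant C\min(q,q^\rho),\qquad g_\Phi(u)\leqslant Cu^{\frac\rho{1+\rho}}\quad\text{for }u\geqslant1.
\end{equation}
We set~$\beta=\frac{\lambda-\rho}{1+\rho}>0$, and we note that~$\frac{1+r_*}2=\frac1{1+\rho}$.

\begin{proof}[Proof of Theorem~\ref{thm-gel}]
\emph{Step 1: the function~$r-r_*$ is integrable.} We first consider~$F$, for which~$s(0)=\Theta(0)=1$.
Since~$g(t,1)$ increases with~$t$, \eqref{scalings}, \eqref{bounds-Phi} and~\eqref{eq-clock} give
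\[g_{\delta_1}(1)\leqslant\frac s\Theta\,\bar g^F(\Theta)\leqslant\frac s\Theta\,g_\Phi(\Theta)
  \leqslant Cs\,\Theta^{-\frac1{1+\rho}}=C\exp\Big(-\frac12\int_0^\theta(r_*-r^F)\,\d\theta'\Big).\]
So the nonnegative function~$r_*-r^F$ is integrable.

For the solution~$f$, Proposition~\ref{prop-comparison} and Lemma~\ref{lemma-order} give~$r\geqslant r^F$
and~$m_1\geqslant m_1^F$. By~\eqref{eq-clock},
\begin{equation}\label{mass-lyapunov}
  0\leqslant\log\frac{m_1(\theta)}{m_1^F(\theta)}=\log m_1(0)-\frac12\int_0^\theta(r-r^F)\,\d\theta'.
\end{equation}
Therefore~$r-r^F$ is integrable, and so is~$r-r_*$.

\medskip
\emph{Step 2: the scales.} By Step~1 and~\eqref{eq-clock}, we have~$s\sim c\,\Theta^{1/(1+\rho)}$. By
Theorem~\ref{thm-convergence} and since~$m_3=1$, we also have~$m_{2+\lambda}\to M_{2+\lambda}(\Phi)$. The first
equation of~\eqref{eq-clock} then gives~$\d t/\d\theta\sim c\,e^{-\beta\theta}$. Hence~$T-t\sim c\,\Theta^{-\beta}$,
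and the asymptotics of~$s$ and~$\Theta$ follow.

\medskip
\emph{Step 3: a uniform bound.} The ratio~$\bar g/\bar g^F$ is nondecreasing in~$u$, with
limit~$m_1/m_1^F$. By~\eqref{mass-lyapunov}, we get~$\bar g\leqslant b\,g_\Phi$ with~$b=m_1(0)$. The
function~$b\,g_\Phi$ is associated with the image of~$\Phi$ under~$x\mapsto bx$. So Lemma~\ref{lemma-gG}
and~\eqref{bounds-Phi} give~$\bar G(q)\leqslant C\min(q,q^\rho)$, uniformly in~$\theta$.

Let~$\Lambda_\theta(u)$ be the moment~$\mu_{1+\lambda}$ of~$\bar f_\theta$, evaluated at~$\bar q(u)$.
Since~$\bar q(u)\geqslant c\,u^{1/(1+\rho)}$, the inequality in~\eqref{bound-mu1}
gives~$\Lambda_\theta(u)\leqslant Cu^{-\beta}$. By dominated convergence in the identity of~\eqref{bound-mu1},
$m_{1+\lambda}\to M_{1+\lambda}(\Phi)$. Hence~$x^{1+\lambda}\bar f_\theta$ converges narrowly,
and~$\Lambda_\theta(u)$ has a limit as~$\theta\to\infty$ for each~$u>0$.

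\medskip
\emph{Step 4: the distribution at time~$T$.} The functions~$g(t,u)$ and~$G(t,q)$ increase with~$t$ and are
bounded by~$M_1$. We denote their limits by~$g(T,u)$ and~$G(T,q)$. We integrate the first equation
of~\eqref{eq-lagrange} from~$t$ to~$T$ at the point~$u=1/\Theta(t)$. In the time variable~$\theta$, this gives
\[\log g\Big(T,\frac1{\Theta(t)}\Big)=\log\frac{s(t)}{\Theta(t)}+\log\bar g_\theta(1)
  +\int_0^\infty\frac{\Lambda_{\theta+\xi}(e^\xi)}{6\,m_{2+\lambda}(\theta+\xi)}\,\d\xi.\]
By Step~3 and dominated convergence, the last two terms have finite limits as~$t\to T$. By Step~2, we
obtain~$g(T,u)\sim c\,u^{\rho/(1+\rho)}$ as~$u\to0$. Moreover, $q(t,u)$ converges
to~$\int_0^u\d v/g(T,v)\sim c\,u^{1/(1+\rho)}$. Therefore~$G(T,q)\sim c\,q^\rho$ as~$q\to0$.

The Laplace transform of~$xf_t$ is~$M_1-G(t,q)$. Its limit is continuous at~$q=0$, and it tends to~$0$ at
infinity because~$G(T,q)\geqslant G(0,q)$. So~$xf_t$ converges narrowly to a measure~$xf_T$
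on~$(0,\infty)$, whose function~$G$ is~$G(T,\cdot)$. The behavior of its tail follows
from~\eqref{tauberian}.
\end{proof}

\end{document}
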